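\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{cons}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Alg}{\mathrm{Alg}}
\newcommand{\CAlg}{\mathrm{CAlg}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\pic}{\mathrm{pic}}
\newcommand{\Et}{\mathrm{Et}}
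\newcommand{\ol}{\overline}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{Telescopic Rigidity of Higher Galois Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $\pi$-finite group $G$, we show that the $G$-Galois extensions of a $T(n)$-local commutative ring spectrum are the same as those of its $K(n)$-localization. For $n\ge2$, this fails for every compact Lie group of positive dimension. The proof approximates $\MU$ by descendable $\EE_m$-rings. The same method compares the $T(n)$-local and $K(n)$-local Picard spectra, and shows that the two Picard groups have the same prime-to-$p$ torsion.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview}

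\subsubsection{Background \& main results}

Fix a prime $p$ and a height $n\ge1$. By the work of Burklund, Hahn, Levy and Schlank \cite{BHLS}, the inclusion $\Sp_{K(n)}\subseteq\Sp_{T(n)}$ is strict for $n\ge2$. One would like to know which invariants can tell the two $\infty$-categories apart. We study this question for Galois extensions, in the sense of Rognes \cite{Rog}, and for invertible objects.

Carmeli, Schlank and Yanovski proved that every finite \emph{abelian} Galois extension of $\Sph_{K(n)}$ lifts to $\Sph_{T(n)}$ \cite[Theorem A]{CSY24}, and Keidar lifted certain non-abelian ones \cite{Kei24}. Burklund, Clausen and Levy have since announced that every finite Galois extension of $\Sph_{K(n)}$ lifts uniquely (see \cite[\S1.1]{Kei24} and \cite{BM}).

Rognes's definition is not restricted to discrete groups. It applies to any $\EE_1$-group whose group algebra is dualizable, and in the monochromatic setting there are two basic supplies of these. One consists of the \emph{$\pi$-finite groups}, such as $B^jC_p$, whose Galois theory is developed in \cite{BCSY,Kei26}. The other consists of the compact Lie groups. We settle the comparison for both. Write $\Gal_G(R)$ for the space of $G$-Galois extensions of $R$.

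\begin{theorem}[Theorem \ref{thm:galois}]\label{A}
For every $R\in\CAlg(\Sp_{T(n)})$ and every $\pi$-finite group $G$, the map
\[
L_{K(n)}\colon \Gal_G(R)\longrightarrow\Gal_G(L_{K(n)}R)
\]
is an isomorphism of spaces.
\end{theorem}

When $G$ is finite and $R$ is the sphere, this is the announced theorem of Burklund, Clausen and Levy, and the priority is theirs. We have not seen their argument, which may also cover other rings $R$, and we do not use their result. To our knowledge the case of higher groups is new, as is the following complement.

\begin{theorem}[Theorem \ref{thm:lie}]\label{B}
Let $n\ge2$ and let $G$ be a compact Lie group of positive dimension. There is a faithful $G$-Galois extension of $\Sph_{T(n)}$ which is not split, but whose $K(n)$-localization is split.
\end{theorem}

Thus, for $n\ge 2$, the conclusion of Theorem \ref{A} holds for a compact Lie group if and only if the group is finite.

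We turn to invertible objects. For odd $p$, a subgroup $\ZZ/(p-1)$ of $\Pic(\Sp_{T(n)})$ was constructed in \cite[Theorem B]{CSY24}. Keidar enlarged it to $\ZZ_p\times\ZZ/(2p^n-2)$, and found an analogue at $p=2$ \cite{Kei24}. These are lower bounds. The next result is an exact comparison for a part of the Picard spectrum.

\begin{theorem}[Theorem \ref{thm:pic} and Corollary \ref{cor:torsion}]\label{C}
Let $H$ be a connective spectrum with $T(i)\otimes H=0$ for $0\le i\le n$. For every $R\in\CAlg(\Sp_{T(n)})$, the map
\[
\Map(H,\pic(R))\longrightarrow\Map(H,\pic(L_{K(n)}R))
\]
is an isomorphism. Moreover, $\Pic(\Sp_{T(n)})\to\Pic(\Sp_{K(n)})$ is an isomorphism on prime-to-$p$ torsion.
\end{theorem}

Taking $H=\ZZ/p^r$ shows that strict $p$-power torsion Picard objects and strict roots of unity lift uniquely. This is what Theorem \ref{A} needs for higher groups. Among finite spectra $H$, the hypothesis cannot be weakened when $n\ge2$ (Remark \ref{rem:sharp}).

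The full Picard groups are different. In \cite[\S1.5]{BHLS}, joint work with Carmeli and Yanovski is announced showing that the kernel of $\Pic(\Sp_{T(n)})\to\Pic(\Sp_{K(n)})$ is infinite for all $n\ge2$. We know of no written proof. In one case we prove a stronger statement.

\begin{theorem}[Theorem \ref{thm:kernel}]\label{D}
For $p\ge7$, the kernel of $\Pic(\Sp_{T(2)})\to\Pic(\Sp_{K(2)})$ has infinite exponent.
\end{theorem}

\subsubsection{Approximating $\MU$}

The two localizations agree on $\MU$-modules. If $\Sph\to\MU$ were descendable, they would therefore agree everywhere. Our main observation is a weak substitute for descendability. For every $m$, there is a sequence of $\EE_m$-rings
\[
\Sph_{(p)}\to B_1\to B_2\to\cdots
\]
in which each $B_k$ is descendable, while the colimit lies in the thick $\otimes$-ideal generated by $\MU$. We obtain $B_k$ by freely killing, as an $\EE_m$-ring, a map of Adams--Novikov filtration $m+2$. The $\EE_m$-operations are too small in dimension to use up this much filtration. Hence the cells of $B_k$ lie above a line of positive slope, and the vanishing lines of \cite{DHS} give descendability.

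Now let $\cF$ be an invariant of $\EE_{m-1}$-rings which satisfies descent and commutes with sequential colimits. It can be computed by descent along each $B_k$. If $\cF$ is moreover \emph{truncated}, one can pass to the colimit inside the totalization, and so $\cF$ cannot distinguish $R$ from $L_{K(n)}R$. We apply this to finite \'etale algebras and to $\Map(H,\pic(-))$. The chromatic Fourier transform of \cite{BCSY} then lets us assemble the two cases along the Postnikov tower of $BG$.

\subsubsection{Euler classes}

A cyclic Galois extension of degree $p^k$ gives, through $C_{p^k}\subset\TT$, a circle bundle with an Euler class. For the layers of the cyclotomic $\ZZ_p$-extension these bundles are $K(n)$-locally trivial. On the other hand, the failure of cyclotomic completeness proved in \cite{BHLS} forces their Euler classes to have unbounded order of nilpotence. This gives Theorem \ref{B}. For Theorem \ref{D}, we play the associated sphere bundles against a gap in the homotopy groups computed in \cite{BHLS}.

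\subsubsection{What remains open}

We do not determine the image of $\Pic(\Sp_{T(n)})$ in $\Pic(\Sp_{K(n)})$. In particular, we do not decide whether the determinant sphere lifts, a problem raised in \cite[\S1.1]{CSY24}. The Picard space is not truncated, so our criterion does not apply to it. We also do not extend Theorem \ref{D} to other heights or to small primes.

\subsection{Conventions}

We use the language of \cite{HTT,HA}, together with the following notation.
\begin{enumerate}
\item We put $\cT=\Sp_{T(n)}$ and $T(0)=\mathbb{Q}$. Outside \S\ref{sec:approx}, tensor products of $T(n)$-local objects are formed in $\cT$. For $D\in\Alg(\cT)$, we write $\Mod_D$ for left $D$-modules in $\cT$. Mapping spaces are denoted by $\Map$ and mapping spectra by $\map$.
\item For $R\in\CAlg(\cT)$, we put $\ol R=L_{K(n)}R$ and $\pic(R)=\pic(\Mod_R)$. Since $L_n$ is smashing, $L_{K(n)}$ is smashing on $\cT$. Hence $\Mod_{\ol R}$ consists of the $K(n)$-local $\ol R$-modules.
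\item The letter $V$ denotes a finite spectrum of type $n$. The functor $V\otimes-$ is conservative on $\cT$. If $X$ is $L_n^f$-local, then $V\otimes X$ is $T(n)$-local, with $K(n)$-localization $V\otimes L_nX$.
\item A \textbf{$G$-Galois extension} of $R$ is an object $S\in\CAlg(\Mod_R)^{BG}$ for which $R\to S^{hG}$ and $S\otimes_RS\to S^G$ are isomorphisms. Here $S^G$ is the cotensor of $S$ with the space $G$. The extension is \textbf{split} if it is isomorphic to $R^G$, and \textbf{faithful} if $S\otimes_R-$ is conservative.
\end{enumerate}

\section{Descent}

This section contains the general mechanism behind Theorems \ref{A} and \ref{C}. In \S\ref{sec:approx} we construct the rings $B_k$ and prove that they are descendable (Proposition \ref{prop:approx}). In \S\ref{sec:criterion} we deduce a criterion for an invariant to be unchanged by $K(n)$-localization (Proposition \ref{prop:criterion}).

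\subsection{Descendable Approximations}\label{sec:approx}

In this subsection all spectra, including $\Sph$ and $\MU$, are $p$-local, and $\otimes$ is the ordinary smash product. Following Mathew \cite[\S3]{Mat}, we call $B$ \textbf{descendable} if $\Sph$ lies in the thick $\otimes$-ideal generated by $B$.

\begin{cons}
Fix $m\ge1$ and put $q=m+2$. Choose a cell structure on $\MU$ with even cells only, finitely many in each dimension, and a single $0$-cell. For $1\le k\le\infty$, let $J_k$ be the fiber of $\Sph\to\MU^{(2k)}$, and let $Q_k$ be the cofiber of $J_k^{\otimes q}\to\Sph$. Let $B_k$ be the free $\EE_m$-algebra on the $\EE_0$-algebra $\Sph\to Q_k$. Thus $B_\infty\simeq\colim_k B_k$ as $\EE_m$-algebras.
\end{cons}

We need the following input, which rests on a construction of J.~Smith.

\begin{thm}[{\cite[\S4]{DHS}}]\label{thm:smith}
For every $\epsilon>0$, there are a nonzero finite spectrum $Z$ with torsion-free homology and a constant $c$, such that
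\[
\Ext^{s,t}_{\MU_*\MU}(\MU_*,\MU_*Z)=0\qquad\text{for}\quad s>\epsilon(t-s)+c.
\]
\end{thm}

To use it, we record the Adams--Novikov filtration multiplicatively, as in \cite{GIKR}. Passing to such a deformation in order to study $\EE_m$-quotients is an idea we take from Burklund \cite{Bur}. Put
\[
\Gamma^wX=\Tot\big(\tau_{\ge w}(X\otimes\MU^{\otimes\bullet+1})\big).
\]
This is a lax symmetric monoidal functor to filtered spectra, so it takes values in the $\infty$-category $\mathcal M$ of filtered $\Gamma\Sph$-modules. The colimit of the filtration defines a symmetric monoidal, colimit preserving \emph{realization} functor $\mathcal M\to\Sp_{(p)}$. It sends $\Gamma X$ to $X$ when $X$ is bounded below.

Let $S^{d,w}\in\mathcal M$ be the free module characterized by $\map(S^{d,w},Y)\simeq\Sigma^{-d}Y^w$. Both indices add under tensor products, and $\Gamma(\Sigma^{2i}\Sph)\simeq S^{2i,2i}$. We say that a module is \emph{built from} some of the $S^{d,w}$ if it is a finite iterated extension of them, and we call these its \emph{cells}.

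\begin{lem}\label{lem:conn}
Let $0<\epsilon<1$, let $Z$ be as in Theorem \ref{thm:smith}, and put $E=Z\otimes Z^\vee$. There is a constant $c\ge0$ such that, for every $w$, the homotopy of $\Gamma^wE$ is concentrated in degrees $\ge(1-\epsilon)w-c$.
\end{lem}

\begin{proof}
The comodule $\MU_*E$ has a finite filtration by shifts of $\MU_*Z$. Its $\Ext$ groups therefore have a vanishing line of slope $\epsilon$, and in particular vanish for $s>\epsilon t+c$, for some $c \ge 0$. We have
\[
\pi_{t-s}(\Gamma^tE/\Gamma^{t+1}E)\simeq\Ext^{s,t}_{\MU_*\MU}(\MU_*,\MU_*E),
\]
so this quotient is concentrated in degrees $\ge(1-\epsilon)t-c$. These bounds tend to infinity with $t$, and $\lim_t\Gamma^tE=0$. The claim follows.
\end{proof}

\begin{prop}\label{prop:approx}
The ring $B_k$ is descendable for every $k<\infty$. The ring $B_\infty$ lies in the thick $\otimes$-ideal generated by $\MU$.
\end{prop}

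\begin{proof}
The unit of $B_\infty$ factors through $Q_\infty$, so $B_\infty$ is a retract of $B_\infty\otimes Q_\infty$. Moreover, $Q_\infty$ has a finite filtration with quotients $\MU\otimes J_\infty^{\otimes a}$ for $0\le a<q$. This proves the second claim.

Now fix $k<\infty$. The cofiber sequences $\MU^{(2i-2)}\to\MU^{(2i)}\to\bigoplus\Sigma^{2i}\Sph$ induce short exact sequences on homotopy after tensoring with any positive power of $\MU$. They are therefore preserved by $\Gamma$. Hence the fiber $\tilde J$ of $\Gamma\Sph\to\Gamma\MU^{(2k)}$ is built from cells $S^{2i-1,2i}$ with $1\le i\le k$. It follows that $K=\tilde J^{\otimes q}$ is built from cells $S^{d,w}$ with $w-d=q$ and $w\le2kq$.

Let $\tilde B$ be the free $\EE_m$-algebra in $\mathcal M$ on the cofiber of $K\to\Gamma\Sph$. Its realization is $B_k$. It has the standard exhaustive increasing filtration, starting with the unit, whose $j$-th quotient is
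\[
\big(\EE_m(j)_+\otimes(\Sigma K)^{\otimes j}\big)_{h\Sigma_j}.
\]
(To see this, place $K$ in filtration $1$, and use that passing to the associated graded is symmetric monoidal and preserves colimits.) The space $\EE_m(j)_{h\Sigma_j}$ is the unordered configuration space of $j$ points in $\mathbb R^m$, and is equivalent to a finite complex of dimension at most $mj$. The $j$-th quotient is therefore built from cells $S^{d,w}$ with
\begin{equation}\label{eq:cells}
w-d\ \ge\ (q-1)j-mj=j\qquad\text{and}\qquad w\le2kqj.
\end{equation}

Let $\tilde F$ be the fiber of $\Gamma\Sph\to\tilde B$, and let $N\ge1$. Desuspension only increases $w-d$. Hence $\tilde F^{\otimes N}$ has an exhaustive increasing filtration whose $j$-th quotient vanishes for $j<N$, and is built from cells satisfying \eqref{eq:cells} for $j\ge N$.

Apply Lemma \ref{lem:conn} with $\epsilon=1/(4kq)$, and take $N\ge2c+2$. For each of the above cells,
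\[
(1-\epsilon)w-c-d\ \ge\ j-\tfrac j2-c\ \ge\ 1,
\]
so $\map(S^{d,w},\Gamma E)$ is $1$-connective. Thus $\map(\tilde F^{\otimes N},\Gamma E)$ is the limit of a tower that starts at $0$ and has $1$-connective fibers. The maps in this tower are surjective on $\pi_1$, so the limit has trivial $\pi_0$. In particular, the composite $\tilde F^{\otimes N}\to\Gamma\Sph\to\Gamma E$, whose second map is induced by the coevaluation, is null.

Realizing, we find that $F^{\otimes N}\otimes Z\to Z$ is null, where $F$ is the fiber of $\Sph\to B_k$. Hence $Z$ is a retract of the cofiber of this map, which has a finite filtration with quotients $B_k\otimes F^{\otimes a}\otimes Z$. So $Z$ lies in the thick $\otimes$-ideal generated by $B_k$. Since $Z$ has type $0$, so does $\Sph$, by the thick subcategory theorem \cite{HS}.
\end{proof}

\subsection{A Rigidity Criterion}\label{sec:criterion}

Fix $m\ge3$. By \cite[Theorem 1.4]{Bur}, we may choose $V$ to be an $\EE_m$-ring. Such rings were used to study $K(n)$-local Picard groups by Li and Zhang \cite{LZ}. Put
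\[
C_k=L_{T(n)}(V\otimes B_k)\ \in\ \Alg_{\EE_m}(\cT),\qquad 1\le k\le\infty.
\]
By Dunn additivity, $C_k$ is an associative algebra in $\Alg_{\EE_{m-1}}(\cT)$. For $R\in\CAlg(\cT)$ we therefore have a cosimplicial $\EE_{m-1}$-algebra under $R$,
\[
D_k^\bullet(R)=R\otimes C_k^{\otimes\bullet+1}.
\]
It is functorial in $k$ and $R$, and $D_\infty^\bullet(R)\simeq\colim_kD_k^\bullet(R)$.

We call an algebra $D$ in $\cT$ \textbf{torsion} if it receives a map of $\EE_1$-rings from $V$. All the $D_k^j(R)$ are torsion. If $D$ is torsion, then every $D$-module spectrum $M$ is $L_n^f$-local and is a retract of $V\otimes M$, so it is $T(n)$-local. Thus $\Mod_D$ is the ordinary $\infty$-category of $D$-module spectra, and in particular its unit is compact. For the same reason, sequential colimits of torsion algebras are computed in spectra.

\begin{lem}\label{lem:descent}
Let $R\in\CAlg(\cT)$.
\begin{enumerate}
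\item For $k<\infty$, the $\EE_{m-2}$-monoidal functor $\Mod_R\to\Tot\Mod_{D_k^\bullet(R)}$ is an equivalence.
\item The map $D_\infty^\bullet(R)\to D_\infty^\bullet(\ol R)$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We check the hypotheses of the dual of \cite[Corollary 4.7.5.3]{HA}, following \cite[\S3]{Mat}. The Beck--Chevalley condition says that
\[
D'\otimes_DM\simeq(C_k\otimes D')\otimes_{C_k\otimes D}M
\]
for each structure map $D\to D'$ and each $C_k\otimes D$-module $M$. This is clear on free modules, and hence holds in general. The functor $C_k\otimes-$ is conservative, because $B_k$ is descendable and $V\otimes-$ is conservative.

Finally, let $M^\bullet$ be a cosimplicial $R$-module for which $C_k\otimes M^\bullet$ is split. Consider the $p$-local spectra $X$ for which the $\Tot$-tower of $X\otimes V\otimes M^\bullet$ is pro-constant. They form a thick $\otimes$-ideal containing $B_k$, and hence containing the sphere. So the totalization of $V\otimes M^\bullet$ is preserved by $B_k\otimes-$. Since $V\otimes-$ preserves all limits, $C_k\otimes-$ preserves the totalization of $M^\bullet$.

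(2) The fiber $X$ of $V\otimes R\to V\otimes\ol R$ is $L_n^f$-local and $L_n$-acyclic. Both localizations are smashing, and they agree on $\MU_{(p)}$ \cite[\S1]{Hov}. Hence $X\otimes\MU=0$. By Proposition \ref{prop:approx}, we get $X\otimes B_\infty=0$, so $R\otimes C_\infty\simeq\ol R\otimes C_\infty$.
\end{proof}

\begin{prop}\label{prop:criterion}
Let $\cF$ be a functor from $\Alg_{\EE_{m-1}}(\cT)$ to spaces, such that:
\begin{enumerate}
\item $\cF(R)\simeq\Tot\cF(D_k^\bullet(R))$ for all $R\in\CAlg(\cT)$ and all $k<\infty$.
\item $\cF$ preserves sequential colimits of torsion algebras.
\item There is an integer $t$ such that $\cF(D)$ is $t$-truncated for all torsion $D$.
\end{enumerate}
Then $\cF(R)\to\cF(\ol R)$ is an isomorphism for every $R\in\CAlg(\cT)$.
\end{prop}

\begin{proof}
On $t$-truncated spaces, totalization is computed by a fixed finite limit, so it commutes with sequential colimits. Therefore, naturally in $R$,
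\[
\cF(R)\simeq\colim_k\Tot\cF(D_k^\bullet(R))\simeq\Tot\colim_k\cF(D_k^\bullet(R))\simeq\Tot\cF(D_\infty^\bullet(R)).
\]
The claim now follows from Lemma \ref{lem:descent}(2).
\end{proof}

\section{Picard Spectra}

Our first application of Proposition \ref{prop:criterion} is Theorem \ref{C}. The truncatedness comes from the fact that the units of a ring have the same identity component as the ring itself. This is the argument that Ando, Hopkins and Rezk use to bound the discrepancy spectrum \cite[\S4]{AHR}.

\begin{thm}\label{thm:pic}
Let $H$ be a connective spectrum with $T(i)\otimes H=0$ for $0\le i\le n$. For every $R\in\CAlg(\cT)$, the map $\Map(H,\pic(R))\to\Map(H,\pic(\ol R))$ is an isomorphism.
\end{thm}

\begin{proof}
Assume first that $H$ is finite. By the Freudenthal theorem, there is a $d\ge1$ such that $\Sigma^dH\simeq\Sigma^\infty W$, where $W$ is a $(d-1)$-connected finite pointed complex which is itself a suspension. Take $m=d+2$. For an $\EE_{m-1}$-algebra $D$, the space $\cP(D)$ of invertible objects of $\Mod_D$ is a group-like $\EE_d$-space. Put
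\[
\cF(D)=\Map_*(W,B^d\cP(D))\simeq\Map_{\EE_d}(\Omega^dW,\cP(D)).
\]
For commutative $R$, we have $\cF(R)\simeq\Map(H,\pic(R))$. We verify the three conditions of Proposition \ref{prop:criterion}.

Invertible objects commute with limits of monoidal $\infty$-categories. So (1) follows from Lemma \ref{lem:descent}(1) and the second description of $\cF$.

For torsion $D$, invertible modules are compact, and compact modules commute with filtered colimits of ring spectra. Thus $\cP$ preserves sequential colimits of torsion algebras. So does $\cF$, since $B^d$ preserves filtered colimits and $W$ is finite. This is (2).

For (3), note that $W$ is connected, and that the identity component of $\Omega\cP(D)=GL_1(D)$ is equivalent to the zero component of $\Omega^\infty D$. Hence
\begin{equation}\label{eq:loops}
\Omega^{d+1}\cF(D)\simeq\Map_*(W,GL_1(D))\simeq\Map(\Sigma^dH,D).
\end{equation}
This is contractible, as $H$ is $T(n)$-acyclic and $D$ is $T(n)$-local. Since $W$ is a suspension, $\cF(D)$ is a loop space, so all of its components are equivalent. It is therefore $d$-truncated.

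In general, it suffices to write $H$ as a filtered colimit of finite connective spectra satisfying the hypothesis. Since $H$ is torsion, we may assume that it is $\ell$-local for some prime $\ell$. It is enough to factor each map $P\to H$, with $P$ finite and connective, through such a spectrum. The map is killed by some $\ell^a$, so it factors through $P/\ell^a$. If $\ell\ne p$, we are done. If $\ell=p$, suppose inductively that it factors through a finite connective $p$-torsion spectrum $P_i$ of type $\ge i$, where $1\le i\le n$. Since $T(i)\otimes H=0$, the map $P_i\to H$ is killed by a power of a $v_i$-self map of $P_i$. Let $P_{i+1}$ be the cofiber of that power. Then $P_{n+1}$ is as required.
\end{proof}

\begin{cor}\label{cor:torsion}
For every $N$ prime to $p$, the map $\Pic(\Sp_{T(n)})[N]\to\Pic(\Sp_{K(n)})[N]$ on $N$-torsion subgroups is an isomorphism.
\end{cor}

\begin{proof}
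There is a natural short exact sequence
\[
0\to(\pi_0R)^\times/N\to\pi_0\Map(\Sph/N,\pic(R))\to\pi_0\pic(R)[N]\to0.
\]
By Theorem \ref{thm:pic}, the map $\Sph_{T(n)}\to\Sph_{K(n)}$ induces an isomorphism on the middle term. It therefore suffices to show that it induces a surjection on the left term. The map $\ZZ_p\to\pi_0\Sph_{K(n)}$ has a retraction whose kernel consists of nilpotent elements (see \cite[\S5.3]{CSY24}). A unit of the form $1+x$ with $x$ nilpotent is an $N$-th power. Hence $\ZZ_p^\times$ already surjects onto $(\pi_0\Sph_{K(n)})^\times/N$, and this map factors through $(\pi_0\Sph_{T(n)})^\times$.
\end{proof}

\begin{rem}\label{rem:sharp}
Let $n\ge2$, and let $H$ be finite and connective, but not satisfying the hypothesis of Theorem \ref{thm:pic}. Then $T(n)\otimes H\neq0$, and the conclusion fails for $R=\Sph_{T(n)}$. Otherwise it would also hold for $H'=\Sigma^aH\otimes V$ with $a\gg0$, which has type $n$. By \eqref{eq:loops}, the map $\map(H',\Sph_{T(n)})\to\map(H',\Sph_{K(n)})$ would be an isomorphism on homotopy in high degrees, and hence in all degrees by periodicity. This contradicts \cite[Theorem A]{BHLS}.
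\end{rem}

\section{Galois Theory}

We now prove Theorem \ref{A}. In \S\ref{sec:finite} we apply Proposition \ref{prop:criterion} to finite \'etale algebras, which settles the case of finite groups (Corollary \ref{cor:finite}). In \S\ref{sec:higher} we combine this with Theorem \ref{thm:pic} to treat all $\pi$-finite groups (Theorem \ref{thm:galois}).

\subsection{Finite Groups}\label{sec:finite}

Take $m=5$. For $D\in\Alg_{\EE_4}(\cT)$, the $\infty$-category $\Mod_D$ is $\EE_3$-monoidal, so its homotopy category is symmetric monoidal. In this subsection, tensor products and algebras are taken in $\Mod_D$.

\begin{defn}
An $\EE_1$-algebra $S$ in $\Mod_D$ is \textbf{separable} if the multiplication $\mu\colon S\otimes S\to S$ has a section as a map of bimodules. It is \textbf{finite \'etale} if it is separable, dualizable and homotopy commutative. We write $\Et(D)$ for the space of finite \'etale algebras.
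\end{defn}

We first give a characterization that is compatible with limits. Write $\map_{S|S}$ for mapping spectra of bimodules. Composition with $\mu$ gives maps
\begin{equation}\label{eq:center}
\map_{S|S}(S,S\otimes S)\longrightarrow\map_{S|S}(S,S)\longrightarrow\map_{S|S}(S\otimes S,S)\simeq S.
\end{equation}

\begin{lem}\label{lem:center}
If $S$ is finite \'etale, then both maps in \eqref{eq:center} are isomorphisms. The converse holds if $D$ is commutative and $S$ is dualizable.
\end{lem}

\begin{proof}
Let $\sigma$ be a bimodule section of $\mu$, and write $\sigma(1)=\sum e'\otimes e''$ informally. For a bimodule $M$, the spectrum $\map_{S|S}(S,M)$ is the summand of $M$ cut out by the projector $x\mapsto\sum e'xe''$. Suppose that $S$ is homotopy commutative. For $M=S$, the projector is multiplication by $\mu\sigma(1)=1$, so the second map is an isomorphism. For $M=S\otimes S$, it is $\sigma\mu$, so the first map is an isomorphism as well.

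Conversely, if the first map is an isomorphism, then the identity of $S$ lifts to a section of $\mu$. If the second is an isomorphism, then $S$ coincides with its Hochschild cohomology over $D$. This is an $\EE_2$-algebra, so $S$ is homotopy commutative.
\end{proof}

The next two lemmas adapt the arguments of To\"en--Vaqui\'e \cite{TV} and To\"en \cite{Toe} for smooth and proper dg-algebras.

\begin{lem}\label{lem:compact}
The space $\Et(D)$ is $1$-truncated. If $D$ is torsion, then every finite \'etale algebra is a compact object of $\Alg(\Mod_D)$.
\end{lem}

\begin{proof}
An algebra map $S\to T$ is the same as an extension of the right $T$-module $T$ to an $S$-$T$-bimodule \cite[\S4.7.1]{HA}. That is, $\Map_{\Alg}(S,T)$ is the fiber over $T$ of the map of spaces
\begin{equation}\label{eq:bimod}
\{S\text{-}T\text{-bimodules}\}\longrightarrow\{\text{right }T\text{-modules}\}.
\end{equation}
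Take $S=T$ finite \'etale. Then the double loop space of $\Et(D)$ at $S$ is the fiber of the map induced on units by the second map in \eqref{eq:center}. It is contractible by Lemma \ref{lem:center}.

Now let $D$ be torsion, and let $T$ be arbitrary. Since $S$ is dualizable, a compact bimodule is compact as a $T$-module. Conversely, by separability, every bimodule $M$ is a retract of $S\otimes M$, so it is compact whenever it is compact as a $T$-module. The fiber of \eqref{eq:bimod} over $T$ can therefore be computed using compact objects on both sides. These commute with filtered colimits in $T$, and hence so does $\Map_{\Alg}(S,T)$.
\end{proof}

\begin{lem}\label{lem:finitary}
The functor $\Et$ preserves sequential colimits of torsion algebras.
\end{lem}

\begin{proof}
Let $D=\colim D_i$. The functor
\[
\colim_i\Alg(\Mod_{D_i})^\omega\longrightarrow\Alg(\Mod_D)^\omega
\]
on compact objects is fully faithful by adjunction. Its image contains the free algebras on the shifts of $D$, and is closed under finite colimits and retracts. So it is an equivalence. By Lemma \ref{lem:compact}, it remains to prove the following. Let $S_i$ be a compact $D_i$-algebra, with base changes $S_j$ over $D_j$ and $S$ over $D$. If $S$ is finite \'etale, then so is $S_j$ for $j\gg0$.

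The fiber of $S_i\otimes S_i\to S_i$ corepresents derivations \cite[Theorem 7.3.5.1]{HA}, so it is a compact bimodule. Hence $S_i$ is a compact bimodule too. A bimodule section of $S\otimes S\to S$ therefore exists at a finite stage, and $S_j$ is separable for $j\gg0$.

Next, choose a compact $D_j$-module $M_j$ whose base change $M$ is the underlying $D$-module of $S$. Left multiplication gives an algebra map
\[
S_j\to S\to\End(M)\simeq\colim_{l\ge j}\End(M_l).
\]
Since $S_j$ is a compact algebra, after increasing $j$ this makes $M_j$ into an $S_j$-module whose base change is the free $S$-module $S$. By separability, $M_j$ is a retract of $S_j\otimes M_j$, so it is a compact $S_j$-module. The compact $S_j$-modules $M_j$ and $S_j$ become isomorphic in the colimit, and hence at a finite stage. Thus $S_j$ is a compact, and so dualizable, $D_j$-module for $j\gg0$.

Finally, homotopy commutativity is an equality between two maps out of the compact module $S_j\otimes S_j$, so it also holds at a finite stage.
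\end{proof}

\begin{prop}\label{prop:etale}
For every $R\in\CAlg(\cT)$, the map $\Et(R)\to\Et(\ol R)$ is an isomorphism.
\end{prop}

\begin{proof}
Conditions (2) and (3) of Proposition \ref{prop:criterion} are Lemmas \ref{lem:finitary} and \ref{lem:compact}. For (1), algebras, dualizable objects and bimodules all commute with limits of monoidal $\infty$-categories. By Lemma \ref{lem:descent}(1), a point of $\Tot\Et(D_k^\bullet(R))$ is thus a dualizable $R$-algebra $S$ which is finite \'etale over each $D_k^j(R)$. The maps \eqref{eq:center} for $S$ are the totalizations of the corresponding maps over $D_k^\bullet(R)$. By Lemma \ref{lem:center} they are isomorphisms, and $S$ is finite \'etale.
\end{proof}

\begin{cor}\label{cor:finite}
For every finite group $G$ and every $R\in\CAlg(\cT)$, the map $\Gal_G(R)\to\Gal_G(\ol R)$ is an isomorphism.
\end{cor}

\begin{proof}
By a theorem of Ramzi \cite[\S3]{Ram}, in an additive symmetric monoidal $\infty$-category the forgetful functor identifies separable commutative algebras with separable, homotopy commutative $\EE_1$-algebras. So $\Et(R)$ is the space of dualizable separable commutative $R$-algebras. Finite Galois extensions are dualizable and separable \cite[\S6.2, \S9.1]{Rog}. Hence $\Gal_G(R)$ is a union of components of $\Map(BG,\Et(R))$, and likewise for $\ol R$.

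By Proposition \ref{prop:etale}, it remains to show that a dualizable commutative $R$-algebra with a $G$-action is Galois whenever its $K(n)$-localization is. By the nilpotence theorem, $L_{K(n)}\colon\Mod_R\to\Mod_{\ol R}$ sends nonzero rings to nonzero rings. The claim is then \cite[Proposition 2.9]{CSY24}.
\end{proof}

\subsection{Higher Groups}\label{sec:higher}

For a $\pi$-finite space $X$, put
\[
\Gal(X;R)=\Map_{\CAlg_\cT(\mathrm{Pr}^L)}(\cT^X,\Mod_R).
\]
We use the following four facts.
\begin{enumerate}
\item[(F1)] The $\infty$-category $\cT$ is $\infty$-semiadditive, and every $n$-connected $\pi$-finite space has the $T(n)$-homology of a point \cite{CSY22}.
\item[(F2)] For a $\pi$-finite group $G$, there is a natural isomorphism $\Gal(BG;R)\simeq\Gal_G(R)$. Indeed, Keidar identifies the left side with the space of faithful $G$-Galois extensions \cite[Theorem A]{Kei26}. By (F1), every $G$-Galois extension $S$ is faithful, since $M\simeq(S\otimes_RM)^{hG}$ for all $M$.
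\item[(F3)] If each component of a $\pi$-finite space $X$ is an $n$-truncated $p$-space, then $X$ is \emph{affine}: global sections give an equivalence $\cT^X\simeq\Mod_{\one^X}$ \cite[Theorem B]{BCSY}.
\item[(F4)] Let $R_0$ be the height $n$ cyclotomic extension of $\Sph_{T(n)}$ of order $p^r$, which is a faithful finite Galois extension \cite{CSY24}. For a finite $\ZZ/p^r$-module $A$ and $2\le j\le n+1$, the categorified Fourier transform is a symmetric monoidal $\Mod_{R_0}$-linear equivalence
\[
\Mod_{R_0}[\Sigma^{n+1-j}A^*]\simeq\Mod_{R_0}^{B^jA}
\]
\cite[Theorem A and \S5.3]{BCSY}. Here $A^*$ is the Pontryagin dual, and $\Mod_{R_0}[H]$ denotes local systems on $\Omega^\infty H$ with Day convolution, which corepresents $\Map(H,\pic(-))$.
\end{enumerate}

\begin{defn}
A map $X\to Y$ of $\pi$-finite spaces is \textbf{rigid} if, for every $R\in\CAlg(\cT)$, the map
\[
\Gal(X;R)\longrightarrow\Gal(X;\ol R)\times_{\Gal(Y;\ol R)}\Gal(Y;R)
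\]
is an isomorphism. A space $X$ is rigid if $X\to\mathrm{pt}$ is.
\end{defn}

Rigid maps are closed under composition. To test rigidity, fix $\Phi\in\Gal(Y;R)$. For a commutative $R$-algebra $R'$, let
\[
L_\Phi(R')=\Map_{\CAlg_{\cT^Y}(\mathrm{Pr}^L)}(\cT^X,\Mod_{R'})
\]
be the space of lifts of $\Phi$ over $R'$. The map $X\to Y$ is rigid if and only if $L_\Phi(R)\simeq L_\Phi(\ol R)$ for all $R$ and $\Phi$. This condition is local in the following sense.

\begin{lem}\label{lem:local}
Let $R'$ be a commutative $R$-algebra which is dualizable and faithful. If $L_\Phi(R'')\simeq L_\Phi(\ol{R''})$ for every commutative $R'$-algebra $R''$, then $L_\Phi(R)\simeq L_\Phi(\ol R)$.
\end{lem}

\begin{proof}
The functor $R'\otimes_R-$ is conservative and preserves all limits. As in Lemma \ref{lem:descent}, modules satisfy descent along $R\to R'$, and hence so does $L_\Phi$. The same applies to the base change $\ol R\to\ol{R'}$, whose \v{C}ech nerve is the $K(n)$-localization of that of $R\to R'$. Now totalize.
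\end{proof}

\begin{lem}\label{lem:EM}
For a finite abelian $p$-group $A$ and $2\le j\le n+1$, the space $B^jA$ is rigid.
\end{lem}

\begin{proof}
By Lemma \ref{lem:local}, we may assume that $R$ is an $R_0$-algebra. Then (F4) gives a natural isomorphism
\[
\Gal(B^jA;R)\simeq\Map(\Sigma^{n+1-j}A^*,\pic(R)).
\]
The spectrum $\Sigma^{n+1-j}A^*$ is connective and $\pi$-finite, so Theorem \ref{thm:pic} applies.
\end{proof}

\begin{lem}\label{lem:fibration}
Let $F\xrightarrow{i}X\xrightarrow{f}Y$ be a fiber sequence of $\pi$-finite spaces, with $Y$ connected and $\Omega Y$ affine. If $F$ is rigid, then so is $f$.
\end{lem}

\begin{proof}
Let $y\colon\mathrm{pt}\to Y$ be the base point. The fibers of both $y$ and $i$ are isomorphic to $\Omega Y$. Applying affineness fiberwise gives
\[
\cT\simeq\Mod_{y_*\one}(\cT^Y)\qquad\text{and}\qquad\cT^F\simeq\Mod_{i_*\one}(\cT^X).
\]
Since $f^*y_*\one\simeq i_*\one$, we obtain $\cT^X\otimes_{\cT^Y}\cT\simeq\cT^F$.

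Given $\Phi\in\Gal(Y;R)$, put $R'=\Phi(y_*\one)$. By (F1), the local system $y_*\one\simeq y_!\one$ is dualizable, so $R'$ is dualizable. The unit of $\cT^Y$ is a $Y$-indexed colimit of objects isomorphic to $y_!\one$. Hence $R$ is a colimit of modules isomorphic to $R'$, and $R'$ is faithful.

The composite $\cT^Y\to\Mod_R\to\Mod_{R'}$ factors through $\Mod_{y_*\one}(\cT^Y)\simeq\cT$. Therefore $L_\Phi(R'')\simeq\Gal(F;R'')$, naturally in the $R'$-algebra $R''$. As $F$ is rigid, Lemma \ref{lem:local} completes the proof.
\end{proof}

\begin{thm}\label{thm:galois}
For every $\pi$-finite group $G$ and every $R\in\CAlg(\cT)$, the map $\Gal_G(R)\to\Gal_G(\ol R)$ is an isomorphism.
\end{thm}

\begin{proof}
By (F2), we must show that $BG$ is rigid. Let $X$ be the fiberwise $p$-localization of $\tau_{\le n+1}BG\to B\pi_0G$. The fiber $F$ of $BG\to X$ is simply connected, and $\pi_jF$ has order prime to $p$ for $2\le j\le n+1$. Thus $\Omega F$ is connected and $p$-locally $n$-connected, so $\one[\Omega F]\simeq\one$ by (F1). Hence $\cT^F\simeq\Mod_{\one[\Omega F]}\simeq\cT$, and therefore $\cT^X\simeq\cT^{BG}$.

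It remains to show that $X$ is rigid. The space $\tau_{\le1}X=B\pi_0G$ is rigid by Corollary \ref{cor:finite}. For $2\le j\le n+1$, the fiber of $\tau_{\le j}X\to\tau_{\le j-1}X$ is rigid by Lemma \ref{lem:EM}, and $\Omega\tau_{\le j-1}X$ is affine by (F3). So this map is rigid by Lemma \ref{lem:fibration}. Composing these maps shows that $X=\tau_{\le n+1}X$ is rigid.
\end{proof}

\section{Cyclotomic Counterexamples}

In this last section we show where rigidity ends. In \S\ref{sec:euler} we express cyclotomic completion in terms of Euler classes. We use this in \S\ref{sec:lie} for compact Lie groups (Theorem \ref{thm:lie}), and in \S\ref{sec:kernel} for the Picard group (Theorem \ref{thm:kernel}).

\subsection{Euler Classes}\label{sec:euler}

The higher cyclotomic extensions of \cite{CSY24} form a pro-Galois extension of $\Sph_{T(n)}$ with group $\ZZ_p^\times$. The quotient $\ZZ_p^\times\twoheadrightarrow\ZZ_p$ gives a tower of $C_{p^k}$-Galois extensions $A_k$. Let $A_\infty$ be their colimit, on which $\ZZ\subset\ZZ_p$ acts. An object of $\cT$ is \textbf{cyclotomically complete} if it is $A_\infty$-local. This agrees with the notion in \cite{BHLS}, because the full cyclotomic extension is the tensor product of $A_\infty$ with a faithful finite Galois extension.

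Consider the twisting functor
\[
\Phi_k\colon\cT^{BC_{p^k}}\to\cT,\qquad\Phi_k(M)=(A_k\otimes M)^{hC_{p^k}}.
\]
It is symmetric monoidal \cite[Proposition 2.13]{CSY24}, and it preserves limits because $A_k$ is dualizable.

\begin{lem}\label{lem:monodromy}
The lax symmetric monoidal transformation $\Phi_k(M)\to(A_\infty\otimes M)^{h\ZZ}$ becomes an isomorphism after tensoring with $A_\infty$. In particular, it is a $K(n)$-equivalence.
\end{lem}

\begin{proof}
For $j\ge k$, the Galois condition gives $A_\infty\otimes A_j\simeq\prod_{C_{p^j}}A_\infty$, equivariantly for the action on $A_j$. The subgroup $p^j\ZZ$ acts trivially on $M$. After tensoring with $A_\infty$, the map therefore becomes
\[
A_\infty\otimes M\longrightarrow\colim_j\,(A_\infty\otimes M)^{B(p^j\ZZ)}.
\]
Its cofiber is the colimit of $\Sigma^{-1}A_\infty\otimes M$ along multiplication by $p$, which vanishes in $\cT$. The last claim follows from the K\"unneth formula, as $K(n)_*A_\infty$ is a colimit of nonzero rings and hence nonzero.
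\end{proof}

Let $\lambda$ be the standard character of $C_{p^k}\subset\TT$. Applying $\Phi_k$ to the dual of $S^0\to S^\lambda$ gives an invertible object with an \textbf{Euler class},
\[
I_k=\Phi_k(S^{-\lambda}),\qquad e_k\colon I_k\to\one.
\]
The unit circle $S(\lambda)$ is the fiber of $B\ZZ\to BC_{p^k}$. Hence the cofiber of $e_k$ is $\Phi_k(\one^{S(\lambda)})\simeq A_k^{h\ZZ}$. The $I_k$ thus form a sequence over $\one$, whose colimit $I$ is the fiber of $\one\to A_\infty^{h\ZZ}$.

\begin{lem}\label{lem:euler}
Let $M\in\cT$.
\begin{enumerate}
\item For every $b\ge1$, the maps $e_k^{\otimes(b-1)}$ induce an isomorphism
\[
\colim_k\pi_*(V\otimes I_k^{\otimes b}\otimes M)\xrightarrow{\ \sim\ }\pi_*(V\otimes I\otimes M).
\]
\item If $I\otimes M=0$, then $M$ is cyclotomically complete.
\item The invertible object $\Sigma^2I_k$ is $K(n)$-locally trivial.
\end{enumerate}
\end{lem}

\begin{proof}
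Lemma \ref{lem:monodromy}, applied to the unit, gives $A_\infty\otimes I=0$. Hence $A_\infty^{h\ZZ}\otimes I=0$, and so $I^{\otimes b}\to I$ is an isomorphism. This implies (1), since $V\otimes-$ takes colimits in $\cT$ to colimits of spectra. In (2), we have $M\simeq(A_\infty\otimes M)^{h\ZZ}$, which is a finite limit of $A_\infty$-modules. For (3), the composite $B\ZZ\to BC_{p^k}\to B\TT$ is null, so $\ZZ$ acts trivially on $S^{-\lambda}$. Now apply Lemma \ref{lem:monodromy} to $S^{-\lambda}$ and to the unit.
\end{proof}

We shall need the following results of Burklund, Hahn, Levy and Schlank.

\begin{thm}[{\cite[\S1.1, \S1.4 and Theorem D]{BHLS}}]\label{thm:bhls}
\leavevmode
\begin{enumerate}
\item For $n\ge2$, there is a $T(n)$-local spectrum which is not cyclotomically complete.
\item Let $n=2$ and $p\ge7$, and let $\ZZ$ act on the periodic Adams summand $L$ by $\Psi^{1+p}$. For $r\gg0$, one such spectrum is $M=L_{T(2)}K(L^{hp^r\ZZ})$. Moreover, $\pi_*(\Sph/(p,v_1)\otimes M)$ is a free $\mathbb F_p[v_2^{\pm1}]$-module on generators of degrees $u+v$, where either
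\[
u\in\{0,-1,-2\},\qquad v\in\{0,\ 2p-1,\ 2p^2-1,\ 2p^2+2p-2\},
\]
or $u\in\{0,-1\}$ and, for some $0<d<p$, the integer $v$ is one of
\[
2p-1-2d,\quad 2p^2-1-2pd,\quad 2p^2+2p-2-2d,\quad 2p^2+2p-2-2pd.
\]
\end{enumerate}
\end{thm}

By Lemma \ref{lem:euler}(2), it follows that $I\ne0$ for all $n\ge2$.

\subsection{Compact Lie Groups}\label{sec:lie}

\begin{thm}\label{thm:lie}
Let $n\ge2$ and let $G$ be a compact Lie group of positive dimension. There is a faithful $G$-Galois extension of $\Sph_{T(n)}$ which is not split, but whose $K(n)$-localization is split.
\end{thm}

\begin{proof}
Choose a circle $\TT\subseteq G$. Let $C_{p^k}\subset\TT$ act on $G$ by left translation, and let $G$ act on itself by right translation. Then $\one^G$ is a $G$-Galois extension in $\cT^{BC_{p^k}}$, because the two Galois conditions can be checked on underlying objects. Since $\Phi_k$ is symmetric monoidal and preserves limits, $S_k=\Phi_k(\one^G)$ is a $G$-Galois extension of $\Sph_{T(n)}$. It is faithful, as $A_k\otimes S_k\simeq A_k^G$ has the faithful object $A_k$ as a retract.

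The induced action of $\ZZ$ on the $G$-equivariant algebra $\one^G$ is trivial, because $B\ZZ\to B\TT$ is null. By Lemma \ref{lem:monodromy}, the extension $S_k$ is therefore $K(n)$-locally isomorphic to $A_\infty^{h\ZZ}\otimes\one^G$, and hence to the split extension.

We claim that $S_k$ is not split for $k\gg0$. The circle acts freely on the compact manifold $G$, so there is a $\TT$-equivariant map $G\to S(\mathbb C^N)$ for some $N$, which does not depend on $k$. This gives an algebra map $\Phi_k(\one^{S(N\lambda)})\to S_k$. If $S_k$ is split, then its unit map has a retraction. Hence so does the unit map of $\Phi_k(\one^{S(N\lambda)})$, and its fiber $e_k^{\otimes N}\colon I_k^{\otimes N}\to\one$ is null. If this happened for infinitely many $k$, then the isomorphism of Lemma \ref{lem:euler}(1), for $b=N+1$ and $M=\one$, would be zero. This contradicts $I\ne0$.
\end{proof}

\subsection{Exotic Picard Objects}\label{sec:kernel}

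\begin{thm}\label{thm:kernel}
Let $n=2$ and $p\ge7$. The objects $\Sigma^2I_k$ lie in the kernel of
\[
\Pic(\Sp_{T(2)})\longrightarrow\Pic(\Sp_{K(2)}),
\]
and no positive integer annihilates infinitely many of them. In particular, the kernel has infinite exponent.
\end{thm}

\begin{proof}
They lie in the kernel by Lemma \ref{lem:euler}(3). Let $V=\Sph/(p,v_1)$, and let $M$ be as in Theorem \ref{thm:bhls}(2). Modulo $|v_2|=2p^2-2$, each of the degrees listed there is congruent to an integer in $[-2,2p]$ or in $[4p-3,2p^2-2]$. Therefore
\begin{equation}\label{eq:gap}
\pi_s(V\otimes M)=0\qquad\text{for}\quad s\equiv2p+1,\ 2p+2\pmod{2p^2-2}.
\end{equation}

Suppose that $a\ge1$ annihilates $\Sigma^2I_k$ for infinitely many $k$. By Corollary \ref{cor:torsion}, the kernel has no prime-to-$p$ torsion, so we may take $a$ to be a power of $p$. For these $k$, we have $I_k^{\otimes aj}\simeq\Sigma^{-2aj}\one$ for all $j\ge1$.

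Fix $s\in\ZZ$. By Lemma \ref{lem:euler}(1), for every $j\ge1$ the group $\pi_s(V\otimes I\otimes M)$ is a colimit of groups isomorphic to $\pi_{s+2aj}(V\otimes M)$. Since $a$ is invertible modulo $p^2-1$, we can choose $j$ so that $s+2aj$ lies in one of the two residue classes in \eqref{eq:gap}. Hence $\pi_s(V\otimes I\otimes M)=0$. As $s$ was arbitrary, $I\otimes M=0$. By Lemma \ref{lem:euler}(2), the spectrum $M$ is then cyclotomically complete, contradicting Theorem \ref{thm:bhls}.
\end{proof}

\end{document}
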